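\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\F{\mathbb{F}}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\KK{\mathbb{K}}
\newcommand\Qbar{\overline{\mathbb{Q}}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\fo{\mathfrak{o}}
\newcommand\fp{\mathfrak{p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

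\begin{document}

\title{Finite monodromy on pairs of pants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be an orientable surface of finite type and negative Euler characteristic, and let $\rho:\pi_1(\Sigma)\to GL_r(\CC)$ be an arbitrary representation. We prove that $\rho$ has finite image if and only if it has finite image on every pair of pants in $\Sigma$. It follows that a complex representation of a nonabelian free group of finite rank has finite image whenever it has finite image on each free factor of rank two. This removes the unitarity hypothesis from the compact form of Zelmanov's conjecture recently proved by Avni and Gelander.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\Gamma$ be a finitely generated group and $\rho:\Gamma\to GL_r(\CC)$ a representation. By a classical theorem of Schur, $\rho$ has finite image as soon as it has finite image on every cyclic subgroup. When $\Gamma$ is a free group or a surface group, there are much smaller families of subgroups with a geometric meaning, and one would like to know which of them still detect finiteness. This question has come up in at least three settings.

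The first concerns loops on a surface. In positive genus, a semisimple representation into $SL_2(\CC)$ has finite image if every simple loop has finite order \cite{PSW} (see also \cite{BGMW}), a fact with applications to the $p$-curvature conjecture. In higher dimension this fails, by examples of Koberda and Santharoubane \cite{KS} and of Malestein and Putman \cite{MP}. After annuli, the simplest subsurfaces are pairs of pants. Answering a question of Kent, Boggi, Putman and Salter \cite{BPS} showed that the rational homology of a finite cover is spanned by loops lying over pairs of pants. Thus pairs of pants detect finiteness for representations with virtually abelian image.

The second setting is the action of $\mathrm{Aut}(F_n)$, $n\geq3$, on generating tuples. Here the problem is to decide whether a representation of $F_n$ with finite image on every proper free factor has finite image. For representations which extend to $\mathrm{Aut}(F_n)$ this is treated in \cite{baby}. Avni and Gelander \cite{AG} prove it for unitary representations, as a compact form of a conjecture of Zelmanov, by combining an averaging argument for Hodge volumes with a theorem of Hanany.

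The third goes back to a question of Nori \cite{nori}, and asks how much of the fundamental group of a connected curve on a projective surface survives when its irreducible components are killed. Bogomolov and Katzarkov \cite{BK} studied this for the singular fibers of a fibration, and related it to problems of Burnside type. Non-abelian Hodge theory gives an answer for representations of the fundamental group of the whole surface \cite{LR} \cite{eyssidieux} \cite{DY}. It does not apply to a representation of the fiber group whose orbit under monodromy is infinite.

In this paper we treat arbitrary complex representations in all three settings. Let $\Sigma$ be a connected orientable surface of genus $g$ with $m$ punctures, where $2g-2+m>0$. By a \emph{pair of pants} in $\Sigma$ we mean a component $P$ of the complement of a pants decomposition. We regard $\pi_1(P)$ as a subgroup of $\pi_1(\Sigma)$, defined up to conjugacy.

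\begin{theorem}\label{main}
A representation $\rho:\pi_1(\Sigma)\to GL_r(\CC)$ has finite image if and only if $\rho(\pi_1(P))$ is finite for every pair of pants $P$ in $\Sigma$.
\end{theorem}

Several features of the statement should be noted. The representation is not assumed to be unitary or semisimple, nothing is assumed about its mapping class group orbit, and there is no relation between $r$ and $g$. By \cite{KS} and \cite{MP}, pairs of pants cannot be replaced by annuli.

Theorem \ref{main} is deduced from a result on fibered surfaces. By a \emph{semistable fibration} we mean a morphism $f:S\to B$ from a smooth connected projective surface onto a smooth projective curve, together with a section $\sigma$, all defined over $\Qbar\subset\CC$, whose fibers are connected, reduced, and have at worst nodes. Its \emph{fiber group} is the kernel $N$ of $\pi_1(S)\to\pi_1(B)$.

\begin{theorem}\label{fib}
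Let $f:S\to B$ be a semistable fibration, and let $C_0=f^{-1}(b_0)$ be a singular fiber with smooth irreducible components. Let $Q$ be the quotient of $N$ by the normal closure in $\pi_1(S)$ of the images of the fundamental groups of these components. Then every finite dimensional complex representation of $Q$ has finite image.
\end{theorem}

Our strategy has a loose resemblance to Gerhardt's treatment of topological generation \cite{gerhardt}. There a single tuple is replaced by an irreducible variety of tuples. Different specializations supply different properties of the generic tuple, until the list is too restrictive for any unwanted case to remain, and dimension counts connect the algebraic group with the finite groups of Lie type. We work on an irreducible component $X_0$ of $\Hom(Q,GL_r)$, with the information flowing from the finite groups $GL_r(q)$ to characteristic zero.

In outline the argument is as follows. Let $d=\dim X_0$. The generic point of $X_0$ defines a vector bundle with connection on the fibers near $C_0$, whose coordinates are power series in a parameter $\tau$ on $B$. Over a finite field every representation has a finite monodromy orbit, and we show that this makes the reduced series algebraic, with a uniform bound on their heights. A dimension count then shows that in characteristic zero the series generate a field of transcendence degree only $d+1$. The generic connection therefore belongs to an algebraic family which inherits two properties. Its complex specializations have the monodromies parametrized by $X_0$, and its reductions modulo large primes have zero $p$-curvature. These are compatible only if all traces are constant on $X_0$. Once this rigidity is known, monodromy orbits are finite and the results of \cite{DY} apply.

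Several of the tools have a history. Fibrations with prescribed fiber groups are constructed in \cite{BK}, and degenerations are used together with $p$-curvature in \cite{shankar}. Patching covers over rings of integral power series is due to Harbater \cite{harbater}, and its use to prove good reduction is in the spirit of Ihara \cite{ihara}. The dimension count is the auxiliary polynomial method of transcendence theory (compare \cite{bost}). The separation of a rigidity step from a finite orbit step parallels \cite{AG}.

\medskip

We turn to consequences. Once the orders of the finite groups are bounded, only finitely many pairs of pants need to be examined, and the result extends to large characteristic.

\begin{theorem}\label{uniform}
Fix $\Sigma$ and positive integers $r$ and $c$. There are pairs of pants $P_1,\ldots,P_t$ in $\Sigma$ and an integer $M$ with the following property. If $k$ is a field of characteristic zero or greater than $M$, and $\rho:\pi_1(\Sigma)\to GL_r(k)$ satisfies $|\rho(\pi_1(P_i))|\leq c$ for $1\leq i\leq t$, then $|\rho(\pi_1(\Sigma))|\leq M$.
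\end{theorem}

We make no claim about small characteristic, or about the finiteness of $Q$ as an abstract group.

Finally, taking $\Sigma$ to be a punctured sphere settles the problem on free factors over $\CC$, in a stronger form which uses only braids. Two tuples are \emph{Hurwitz equivalent} if they are related by a sequence of moves replacing adjacent entries $(x,y)$ by $(xyx^{-1},x)$, and the inverses of such moves.

\begin{theorem}\label{free}
Let $n\geq2$.
\begin{itemize}
\item[$(i)$] If $x_1,\ldots,x_n\in GL_r(\CC)$ generate an infinite group, then there is a Hurwitz equivalent tuple $(y_1,\ldots,y_n)$ such that $\langle y_1\cdots y_a,\ y_{a+1}\cdots y_b\rangle$ is infinite for some $1\leq a<b\leq n$.
\item[$(ii)$] If $\rho:F_n\to GL_r(\CC)$ has finite image on every free factor of rank two, then $\rho$ has finite image.
\end{itemize}
\end{theorem}

\section{Preliminary results}

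In this section we record three general facts, and then construct the power series on which the proof depends. Throughout, $f:S\to B$ is a semistable fibration, $C_b=f^{-1}(b)$, and $B^\circ$ is the set of $b$ for which $C_b$ is smooth. Base points in $S$ are taken on $\sigma$.

\begin{lemma}\label{top}
Let $b\in B^\circ$. Then $\pi_1(S)$ is the quotient of $\pi_1(C_b)\rtimes\pi_1(B^\circ)$ by the normal closure of the vanishing cycles and of the small loops around the points of $B\setminus B^\circ$. In particular $\pi_1(S)=N\rtimes\pi_1(B)$, and the fundamental group of every fiber maps onto $N$.
\end{lemma}

\begin{proof}
Over $B^\circ$ the map $f$ is a fiber bundle with a section. The preimage of a small disc around any other point retracts onto the singular fiber, which is obtained from a nearby fiber by collapsing the vanishing cycles. Now apply van Kampen's theorem.
\end{proof}

The next statement is contained in Theorem A of \cite{DY}. Results of this kind originate in \cite{LR} and \cite{eyssidieux}.

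\begin{theorem}\label{shaf}
Let $V$ be a smooth complex projective variety, and let $\psi$ be a complex representation of $\pi_1(V)$ whose image has reductive Zariski closure. Let $Z\subset V$ be connected and Zariski closed. If $\psi$ has finite image on the fundamental group of the normalization of each irreducible component of $Z$, then $\psi$ has finite image on $\pi_1(Z)$.
\end{theorem}

Given a derivation $\partial$ and a square matrix $\Omega$, define
\begin{equation}\label{iter}
\Omega_1=\Omega,\qquad \Omega_{n+1}=\partial\Omega_n+\Omega\,\Omega_n.
\end{equation}
Thus $\Omega_n$ is the result of applying $(\partial+\Omega)^n$ to the identity matrix. The following lemma is in the spirit of Dwork \cite{dwork}, and is closely related to the properness theorem of Laszlo and Pauly \cite{LP}. We give a direct proof.

\begin{lemma}\label{pcurv}
Let $C$ and $W$ be smooth connected complex algebraic curves, with $C$ projective. Let $z$ be a nonconstant rational function on $C$, and let $\partial=d/dz$ act on $\CC(W\times C)$, killing $\CC(W)$. Let $\cV$ be a rank $r$ vector bundle on $W\times C$ with an algebraic connection along $C$, given in some rational frame by $\partial+\Omega$. Assume there is a finitely generated subring $\cA$ of $\CC(W\times C)$ such that $\Omega_p\in pM_r(\cA)$ for all large primes $p$. Then the character of the monodromy of $\cV|_{\{w\}\times C}$ is independent of $w\in W$.
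\end{lemma}

\begin{proof}
By the cyclic vector lemma (Lemme II.1.3 of \cite{deligne}), the equation for horizontal sections is equivalent over $\CC(W\times C)$ to a scalar equation $\mathcal{D}y=0$, where
$$\mathcal{D}=\partial^r+a_1\partial^{r-1}+\cdots+a_r.$$
Let $w_0$ be a point of the smooth completion $\overline W$, and let $v$ be the valuation along $\{w_0\}\times C$. The derivation $\partial$ preserves the valuation ring of $v$ and kills a uniformizer. We claim that $v(a_i)\geq0$ for all $i$.

All of the data are defined over a finitely generated subring of $\CC$. Specialize at a general closed point of this ring, of large residue characteristic $p$. We obtain a function field $F$ of characteristic $p$, with a valuation $v$ and a derivation $\partial$ having the same two properties, such that the values $v(a_i)$ are unchanged, $\partial^p=0$, and $\Omega_p=0$. By Cartier's theorem (Theorem 5.1 of \cite{katz}), the differential module over $F$ is trivial. So $\mathcal{D}$ has a solution $y\in F^\times$, and $\mathcal{D}=\mathcal{D}'\cdot(\partial-\partial y/y)$, where $\mathcal{D}'$ again defines a trivial module. By induction, $\mathcal{D}$ is a product of operators $\partial-\partial y/y$ with $y\in F^\times$. Writing $y$ as a unit times a power of the uniformizer shows that $v(\partial y/y)\geq0$. The claim follows.

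Hence the $a_i$ are holomorphic at all but finitely many points of $\{w_0\}\times C$. Any loop $\gamma$ in $C$ may be moved off these points, and the monodromy of $\mathcal{D}$ along $\{w\}\times\gamma$ is then holomorphic for $w$ near $w_0$. So the trace of the monodromy of $\cV$ along $\gamma$, which is a holomorphic function on $W$, extends holomorphically to $\overline W$. It is therefore constant.
\end{proof}

Now assume the hypotheses of Theorem \ref{fib}, and fix $r$. Let $\Phi$ be the fundamental group of the dual graph of $C_0$. It is the quotient of $\pi_1(C_0)$ obtained by killing the components, so $Q$ is a quotient of $\Phi$ by Lemma \ref{top}. Orient the edges of the graph and choose a spanning tree. A homomorphism $\rho$ from $\Phi$ to any group is then the same as a tuple $(c_\nu)$ indexed by the nodes $\nu$ of $C_0$, with $c_\nu=1$ on the tree.

In this way $\Hom(Q,GL_r)$ is a closed subscheme of a power of $GL_r$ over $\ZZ$. The group $\pi_1(B)$ acts on $Q$, and hence on this scheme. Fix an irreducible component $X_0$ of $\Hom(Q,GL_r)_{\Qbar}$, put $d=\dim X_0$, and let $X$ be the union of the finitely many $\pi_1(B)$-translates of $X_0$.

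For a component $Z$ of $C_0$, write $\nu_Z$ for the sum of the nodes lying on $Z$. Choose a line bundle $H$ on $S$ such that
\begin{equation}\label{deg}
\deg H|_Z(-\nu_Z)\geq 2\,\mathrm{genus}(Z)\quad\text{for every }Z.
\end{equation}
Let $K$ be a large number field, and let $\fo$ be a principal ideal domain obtained from its ring of integers by inverting a sufficiently divisible integer. We may arrange the following.

\begin{itemize}
\item[-] The components of $X$ are defined over $K$. The fibration has a flat model $f:\cS\to\cB$, where $\cS$ and $\cB$ are smooth and projective over $\fo$ with geometrically connected fibers, and $\sigma$, $b_0$ and $H$ extend to the model.
\item[-] The components of $C_0$ are smooth over $\fo$ with geometrically connected fibers, and they meet only along the nodes, which are disjoint sections.
\item[-] A rational function $\tau$ on $\cB$ generates the ideal of $b_0$ near $b_0$, and a rational function $z$ on $\cS$ generates the ideal of $\sigma$ near $\sigma(b_0)$.
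\item[-] The ideal of each node $\nu$ is generated near $\nu$ by functions $x_\nu,y_\nu$ with $x_\nu y_\nu=\tau$.
\item[-] A rational section $\eta$ generates $H$ near $\sigma(b_0)$ and near the nodes. We use $\eta$ to regard sections of $H$ as functions.
\end{itemize}

Let $R$ be the coordinate ring of the Zariski closure of $X$ in $\Hom(Q,GL_r)_{\fo}$. It is a reduced, flat, finitely generated $\fo$-algebra, and $\Spec R$ is stable under $\pi_1(B)$. Let $R_{\leq j}$ consist of the elements given by polynomials of degree at most $j$ in the entries of the matrices $c_\nu^{\pm1}$. Since $\dim X=d$,
\begin{equation}\label{hilb}
\dim_K (R_{\leq j}\otimes K)=O(j^d).
\end{equation}

For a noetherian $\fo$-algebra $\Lambda$, put $S_{\Lambda[[\tau]]}=\cS\times_{\cB}\Spec\Lambda[[\tau]]$. Its completion along $\tau=0$ is a formal scheme supported on $C_0\otimes\Lambda$. Let $U\subset C_0$ be the complement of the nodes, which is affine. Let $U_\nu$ be the union of $\nu$ and the two components of $U$ adjacent to it. Given $\rho:\Phi\to GL_r(\Lambda)$, glue the trivial rank $r$ bundles on the formal open sets $U$ and $U_\nu$, by the identity on the component $y_\nu=0$ and by $c_\nu$ on the component $x_\nu=0$. We label the branches so that these transition matrices have monodromy $\rho$.

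The transition matrices are constant, so the resulting bundle has a relative connection. By Grothendieck's existence theorem (\cite{EGA}, III.5), both are algebraic. We denote this bundle with connection on $S_{\Lambda[[\tau]]}$ by $\cV_\rho$. As $\sigma(b_0)\in U$, a section of $\cV_\rho\otimes H$ has an \emph{expansion} in $\Lambda[[\tau,z]]^r$, taken with respect to the horizontal frame on $U$.

If $G$ is a finite group and $\rho:\Phi\to G$, the same gluing gives a finite \'etale $G$-torsor $T_\rho$ on $S_{\Lambda[[\tau]]}$. It is \emph{framed}, meaning that it is equipped with a trivialization along $\sigma$. When $G=GL_r(q)$ and $\Lambda$ is a field containing $\F_q$, the vector bundle associated to $T_\rho$ is $\cV_\rho$.

\begin{lemma}\label{basis}
Let $\cV$ be the bundle attached to the tautological representation $Q\to GL_r(R)$. There are sections $s_1,\ldots,s_h$ of $\cV\otimes H$ with the following properties.
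\begin{itemize}
\item[$(i)$] Let $\rho$ be a point of $\Spec R$ with values in a field $k$. Then the $s_i$ specialize to a $k[[\tau]]$-basis of $H^0(S_{k[[\tau]]},\cV_\rho\otimes H)$, and they generate $\cV_\rho\otimes H$. On the fiber $\tau=0$ they give a basis of $H^0$, and $H^1$ vanishes.
\item[$(ii)$] In the expansion of $s_i$, the coefficient of $\tau^jz^l$ lies in $(R_{\leq j+1})^r$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal{M}$ be the module of sections of $H$ on the formal open set $U$ over $\fo$. It is $\tau$-adically complete and has no $\tau$-torsion. On the two branches at a node $\nu$, an element $s\in\mathcal{M}$ has Laurent expansions
$$\sum_{i\in\ZZ}a_{\nu,i}(s)\,x_\nu^i\qquad\text{and}\qquad\sum_{i\in\ZZ}b_{\nu,i}(s)\,y_\nu^i.$$
The coefficients lie in $\fo[[\tau]]$ and tend to zero as $i\to-\infty$. Recording those with $i\leq0$ defines a map $\lambda$ from $\mathcal{M}$ to a completed direct sum $\mathcal{P}$ of copies of $\fo[[\tau]]$.

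By \eqref{deg} we have $H^1(Z,H(-\nu_Z))=0$. Hence modulo $\tau$ the map $\lambda$ is surjective, with kernel the free $\fo$-module $\bigoplus_ZH^0(Z,H(-\nu_Z))$. It follows that $\lambda$ has a continuous linear right inverse $\iota$, and that $\mathcal{M}=\mathcal{M}_0\oplus\iota(\mathcal{P})$, where $\mathcal{M}_0=\ker\lambda$ is free of finite rank. This decomposition persists for the completed base change $\mathcal{M}_\Lambda$ to any $\Lambda$.

A section of $\cV_\rho\otimes H$ is an element $s\in\mathcal{M}_\Lambda^r$ which, after multiplication by $c_\nu$ on the second branch, is regular at each $\nu$. Regularity may be tested in the completion $\Lambda[[x_\nu,y_\nu]]$. Every element of this ring is uniquely of the form $u_0+\sum_{i\geq1}u_ix_\nu^i+\sum_{i\geq1}v_iy_\nu^i$ with coefficients in $\Lambda[[\tau]]$. Since $x_\nu y_\nu=\tau$, the conditions on $s$ are
\begin{equation}\label{glue}
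a_{\nu,0}=c_\nu b_{\nu,0},\qquad a_{\nu,-i}=\tau^ic_\nu b_{\nu,i},\qquad b_{\nu,-i}=\tau^ic_\nu^{-1}a_{\nu,i}\qquad(i\geq1).
\end{equation}

Given $u\in(\mathcal{M}_0)_\Lambda^r$ and vectors $\beta_\nu\in\Lambda[[\tau]]^r$, let $e(u,\beta)$ be the sum of $u$ and the image under $\iota$ of the element whose coordinates with $i=0$ are $(c_\nu\beta_\nu,\beta_\nu)$ and whose other coordinates vanish. Let $\mathcal{L}(s)$ be the image under $\iota$ of the element whose coordinates with $i=0$ vanish, and whose coordinates of index $-i<0$ are
$$\bigl(\tau^{i-1}c_\nu b_{\nu,i}(s),\ \tau^{i-1}c_\nu^{-1}a_{\nu,i}(s)\bigr).$$
Then \eqref{glue} holds if and only if $s=e(u,\beta)+\tau\mathcal{L}(s)$ for some pair $(u,\beta)$, which is necessarily unique. Equivalently,
\begin{equation}\label{neumann}
s=\sum_{j\geq0}\tau^j\mathcal{L}^j\bigl(e(u,\beta)\bigr).
\end{equation}

Take $\Lambda=R$, and let $(u,\beta)$ run through a basis defined over $\fo[[\tau]]$. This gives $s_1,\ldots,s_h$. Both $e$ and $\mathcal{L}$ have degree at most one in the entries of the $c_\nu^{\pm1}$, so $(ii)$ follows from \eqref{neumann}.

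The construction commutes with specialization and with reduction modulo $\tau$, which gives the statements about bases. On $C_0\otimes k$, the subsheaf of $\cV_\rho\otimes H$ consisting of the sections vanishing at the nodes is $\bigoplus_ZH|_Z(-\nu_Z)^r$, and the quotient is supported at the nodes. By \eqref{deg} the subsheaf is globally generated and has no $H^1$, so the same holds for $\cV_\rho\otimes H$ on this fiber. Nakayama's lemma and properness give generation on $S_{k[[\tau]]}$.
\end{proof}

Let $I$ be a list of $h$ pairs $(l,a)$, with $l\geq0$ and $1\leq a\leq r$. Take the coefficient of $z^l$ in the $a$th coordinate of the expansion of each $s_i$, and let $\mu_I\in R[[\tau]]$ be the determinant of the resulting $h\times h$ matrix. By Lemma \ref{basis},
\begin{equation}\label{minor}
\text{the coefficient of $\tau^j$ in $\mu_I$ lies in $R_{\leq j+h}$.}
\end{equation}

\section{Proof of Theorems \ref{main} and \ref{fib}}

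We keep the notation of Section 2, and begin with the specializations to finite groups. It is essential in the next lemma that the order of $G$ may be divisible by the characteristic.

\begin{lemma}\label{reduction}
Let $\F_q$ be the residue field of a maximal ideal of $R$, let $k=\overline{\F}_q$ and $G=GL_r(q)$, and let $\bar\rho:Q\to G$ be the corresponding representation. There are a connected finite \'etale cover $Y\to\cB_k$ and a framed $G$-torsor $T$ on $S_Y=\cS\times_{\cB}Y$ with the following property. For each $y\in Y$ above $b_0$, the pullback of $T$ to $S_{k[[\tau]]}$ at $y$ is the framed torsor $T_{\rho_y}$, where $\rho_y$ runs through the $\pi_1(B)$-orbit of $\bar\rho$.
\end{lemma}

\begin{proof}
We first work over $\CC$. The stabilizer $\Pi$ of $\bar\rho$ has finite index in $\pi_1(B)$. Let $Y\to B$ be the corresponding cover. Then $\pi_1(S_Y)=N\rtimes\Pi$, and the homomorphism $(n,\gamma)\mapsto\bar\rho(n)$ defines a framed $G$-torsor $T$ on $S_Y$. For any $b\in B(\CC)$, the points of $Y$ above $b$ give framed torsors on $C_b$ whose monodromies run once through the orbit of $\bar\rho$, transported to $b$. As $\pi_1(C_b)$ maps onto $N$,
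\begin{equation}\label{distinct}
\text{these framed torsors on $C_b$ are pairwise nonisomorphic.}
\end{equation}

Choose a number field $K'\supset K$ over which $Y$, the framed torsor $T$, and the points $y$ above $b_0$ are defined. Let $\fo'$ be the localization of its ring of integers at a prime above the kernel of $\fo\to\F_q$, and extend $\fo\to k$ to $\fo'$. Let $E\subset K'((\tau))$ be the field of fractions of $\fo'[[\tau]]$. It contains $K'(B)$.

Each $y$ above $b_0$ extends to a point $\tilde y\in Y(K'[[\tau]])$ over $B$. The pullback of $T$ along $\tilde y$ agrees with $T_{\rho_y}$ on the closed fiber, and hence on all of $S_{K'[[\tau]]}$ (\cite{SGA}, X.2.1). But $T_{\rho_y}$ is defined over $\fo'[[\tau]]$. Embed $K'((\tau))$ in $\CC$ over $K'$, so that $\tilde y$ becomes a complex point of $Y$. If $\theta\in\mathrm{Aut}(\CC/E)$, then $\tilde y$ and $\theta(\tilde y)$ lie above the same point of $B$ and give isomorphic framed torsors. By \eqref{distinct} they are equal. Hence $\tilde y$ is rational over $E$. A framed torsor on a connected curve has no nontrivial automorphisms, so the isomorphism with $T_{\rho_y}$ is also defined over $E$. We conclude that
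\begin{equation}\label{split}
Y\times_B\Spec E=\coprod_y\Spec E,\qquad T\times_B\Spec E=\coprod_y (T_{\rho_y})_E.
\end{equation}

Let $\mathcal{Y}$ and $\mathcal{T}$ be the normalizations of $\cB_{\fo'}$ in $Y$ and of $\cS_{\fo'}$ in $T$. The morphism $\Spec\fo'[[\tau]]\to\cB_{\fo'}$ is regular, being a completion of an excellent scheme (\cite{EGA}, IV.7.8.3), so base change along it commutes with normalization. By \eqref{split}, it therefore takes $\mathcal{Y}$ and $\mathcal{T}$ to $\coprod_y\Spec\fo'[[\tau]]$ and $\coprod_yT_{\rho_y}$, which are \'etale covers.

The image of this flat morphism contains the generic point of the special fiber of $\cB_{\fo'}$. So $\mathcal{Y}\to\cB_{\fo'}$ and $\mathcal{T}\to\cS_{\fo'}$ are \'etale above the generic points of the special fibers. They are also \'etale over $K'$. By purity of the branch locus (\cite{SGA}, X.3.1) they are \'etale everywhere. The map $T\to S_Y$, the action of $G$ and the framing extend by normality.

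Now base change to $k$. The curve $\mathcal{Y}_k$ is connected, since $\mathcal{Y}$ is smooth and proper over $\fo'$ with geometrically connected generic fiber.
\end{proof}

The degree of $Y$ is uncontrolled as $q$ grows. It cancels in the following estimate, which is why a uniform statement over $R$ is possible.

\begin{proposition}\label{zero}
Fix finitely many of the lists $I$. There is a positive integer $\kappa$ with the following property. Let $n\geq1$, and let $\Theta\in\fo[\tau,(t_I)]$ be homogeneous of degree $n$ in the variables $t_I$ and of degree at most $n$ in $\tau$. If $\Theta(\tau,(\mu_I))\in R[[\tau]]$ is divisible by $\tau^{\kappa n}$, then it is zero.
\end{proposition}

\begin{proof}
Choose $l_0$ greater than every $l$ occurring in the given lists. Let $\mathcal{J}=f_*(H/H(-l_0\sigma))$, a vector bundle on $\cB$. Near $b_0$ it has the basis $z^l\eta$, $0\leq l<l_0$. Choose an effective divisor $\Delta$ on $\cB$, disjoint from $b_0$, which bounds the poles of the dual basis and of $\tau$. It contains no fiber of $\cB\to\Spec\fo$, so it has the same degree on all of these fibers. Take
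$$\kappa>(h+1)\deg\Delta+h\,\chi(B,\cO_B)-r\,\chi(S,H).$$

The ring $R$ is reduced and finitely generated over $\ZZ$, so the intersection of its maximal ideals is zero. It thus suffices to show that $\Theta(\tau,(\mu_I))$ vanishes at each point $\bar\rho$ as in Lemma \ref{reduction}. Let $Y$ and $T$ be given by that lemma, and let $\delta$ be the degree of $Y\to\cB_k$. Let $\mathcal{W}$ be the rank $r$ vector bundle on $S_Y$ associated to $T$, and put $\cE=f_*(\mathcal{W}\otimes H)$. By Lemma \ref{basis}, $\cE$ is a vector bundle of rank $h$ on $Y$, and $R^1f_*(\mathcal{W}\otimes H)$ is torsion. Hence
$$\chi(Y,\cE)\geq\chi(S_Y,\mathcal{W}\otimes H)=r\delta\,\chi(S,H).$$
The equality holds because $\mathcal{W}$ becomes trivial on $T$, and Euler characteristics are multiplicative in finite \'etale covers. By Riemann--Roch on $Y$,
\begin{equation}\label{height}
-\deg\cE\leq\delta\bigl(h\,\chi(B,\cO_B)-r\,\chi(S,H)\bigr).
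\end{equation}

Since $T$ is \'etale, its framing extends uniquely to each infinitesimal neighborhood of $\sigma$. Restriction of sections therefore gives a map $\cE\to\mathcal{J}_Y^r$, and each pair $(l,a)$ gives a map $\cE\to\cO_Y(\Delta)$. Taking determinants, each $I$ gives a global section $\tilde\mu_I$ of $(\det\cE)^{-1}(h\Delta)$. At a point $y$ above $b_0$, and in the basis of Lemma \ref{basis}, the power series expansion of $\tilde\mu_I$ is the specialization of $\mu_I$ at $\rho_y$. Here we use the stability of $\Spec R$ under $\pi_1(B)$, which ensures that every $\rho_y$ is a point of $\Spec R$.

Now $\Theta(\tau,(\tilde\mu_I))$ is a section of the $n$th power of $(\det\cE)^{-1}((h+1)\Delta)$. By \eqref{height} this power has degree less than $\kappa n\delta$. The section vanishes to order at least $\kappa n$ at each of the $\delta$ points above $b_0$. As $Y$ is connected, it is zero, and so is its expansion at the point corresponding to $\bar\rho$.
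\end{proof}

We now pass to the generic point of $X_0$. Put $\KK=K(X_0)((\tau))$, a field containing $K(B)$. Let $C$ be the generic fiber of $f$ over $K(B)$, and regard $\cV$ as a bundle with connection on $C_\KK$. A section of $\cV\otimes H$ on this curve is determined by its expansion, so some minor $\mu_J$ is nonzero in $\KK$. Let
$$L=K(B)\bigl(\mu_I/\mu_J:\text{ all }I\bigr)\subset\KK.$$
Let $e_1,\ldots,e_h$ be the basis of $H^0(C_\KK,\cV\otimes H)$ whose matrix of coefficients indexed by $J$ is the identity. By Cramer's rule, each coefficient of each $e_i$ is one of the ratios $\mu_I/\mu_J$. So the expansions of the $e_i$ lie in $L[[z]]^r$.

\begin{corollary}\label{trdeg}
The transcendence degree of $L$ over $K$ is at most $d+1$.
\end{corollary}

\begin{proof}
Fix finitely many lists $I$, including $J$, and let $V_n$ be the $K$-span of the series $\Theta(\tau,(\mu_I))$, with $\Theta$ of the degrees allowed in Proposition \ref{zero}. By that proposition, an element of $V_n$ is determined by its first $\kappa n$ coefficients. These lie in $R_{\leq(\kappa+h)n}\otimes K$ by \eqref{minor}. So \eqref{hilb} gives $\dim V_n=O(n^{d+1})$.

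After division by $\mu_J^n$, the image of $V_n$ in $\KK$ contains all monomials of degree at most $n$ in $\tau$ and the chosen ratios $\mu_I/\mu_J$. Hence no $d+2$ of these elements are algebraically independent. Finally, $K(B)$ is algebraic over $K(\tau)$.
\end{proof}

Next we consider the complex specializations. Fix a transcendence basis $\xi_1,\ldots,\xi_d$ of $K(X_0)$ over $K$. The derivations $\partial/\partial\xi_i$ and $\partial/\partial\tau$ act on $\KK$. For $\rho\in X_0(\CC)$ and $b$ near $b_0$, let $\cV_{\rho,b}$ be the flat bundle on $C_b$ with monodromy $\rho$.

\begin{lemma}\label{analytic}
The elements of $L$ are the expansions in $\tau$ of meromorphic functions on a connected analytic open subset $\cU$ of $X_0(\CC)\times B(\CC)$. Moreover, the following hold.
\begin{itemize}
\item[$(i)$] At every point $(\rho,b)$ of a dense open subset $\cU'\subset\cU$, the expansions of the $e_i$ specialize to those of a basis of $H^0(C_b,\cV_{\rho,b}\otimes H)$, and this basis generates the bundle.
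\item[$(ii)$] There are $\varphi_0,\ldots,\varphi_d\in L$ whose Jacobian with respect to $\tau,\xi_1,\ldots,\xi_d$ is nonzero.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\rho_0$ be a smooth point of $X_0(\CC)$ at which the $\xi_i$ are local coordinates, and let $\cU$ be a small polydisc around $(\rho_0,b_0)$. The preimage in $S$ of a small disc around $b_0$ retracts onto $C_0$. So the $\cV_{\rho,b}$ form a holomorphic family of bundles over $\cU$, whose completion along $\tau=0$ is given by the transition matrices used to define $\cV$.

By Lemma \ref{basis} and Grauert's theorem, after shrinking $\cU$ the direct image of this family twisted by $H$ is free of rank $h$, commutes with base change, and generates the bundles $\cV_{\rho,b}\otimes H$. The minors $\mu_I^{\rm an}$ of a basis are holomorphic on $\cU$. By Lemma \ref{basis} and GAGA, the $s_i$ give a basis of the same direct image modulo each power of $\tau$. Hence $\mu_I^{\rm an}=u\mu_I$ for all $I$, where $u$ is a unit of $\cO^{\rm an}_{X_0,\rho_0}[[\tau]]$. Thus $\mu_I/\mu_J=\mu_I^{\rm an}/\mu_J^{\rm an}$. This proves the first assertion, and also $(i)$, with $\cU'$ defined by $\tau\mu_J^{\rm an}\neq0$.

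The holomorphic functions $\tau$ and $\mu_I/\mu_J$ separate the points of $\cU'$. Indeed, their values determine $b$ and the germs at $\sigma(b)$ of the sections $e_i$, written in a horizontal frame. These germs continue to multivalued meromorphic functions from $C_b$ to $\CC^r$, which transform by $\rho$ and span $\CC^r$ at a general point. So they determine $\rho$ on $\pi_1(C_b)$, which maps onto $Q$.

Among these functions choose a maximal set with generically independent differentials. Near a general point, all the others are constant on the fibers of the map which this set defines. The fibers must then be points, so the set has $d+1$ elements. This proves $(ii)$.
\end{proof}

By Corollary \ref{trdeg} and Lemma \ref{analytic}, the transcendence degree of $L$ is exactly $d+1$. This equality lets us combine the two kinds of specialization.

\begin{proposition}\label{rigid}
For every $\gamma\in Q$, the function $\rho\mapsto\mathrm{tr}\,\rho(\gamma)$ is constant on $X_0$.
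\end{proposition}

\begin{proof}
We first show that $\cV$ and its connection are defined over $L$. The fields $\KK$ and $L((z))$ are linearly disjoint over $L$ in $\KK((z))$, and hence
\begin{equation}\label{disjoint}
\KK(C)\cap L((z))=L(C).
\end{equation}
Renumber the $e_i$ so that $e_1/\eta,\ldots,e_r/\eta$ is a rational frame of $\cV$, and let $\Psi\in M_r(L[[z]])$ have their expansions as its columns. Put $\partial=d/dz$. In this frame the connection is $\partial+\Omega$ with $\Omega=\Psi^{-1}\partial\Psi$, and $e_i/\eta$ has coordinate vector $\Psi^{-1}e_i$. By \eqref{disjoint}, all of these have entries in $L(C)$. Since the $e_i$ generate $\cV\otimes H$, the bundle and its connection descend to $C_L$.

We can therefore choose a finitely generated $\fo$-subalgebra $A\subset L$ containing $\varphi_0,\ldots,\varphi_d$, such that $\Spec A$ maps to $\cB$, the curve $C_A=\cS\times_{\cB}\Spec A$ is smooth over $A$ with connected geometric fibers, and the bundle with connection extends to $C_A$. After localizing $A$, there is a fiberwise dense affine open set $\Spec\cA\subset C_A$ on which the frame is a basis and $z$ is an \'etale coordinate, and such that expansion along $\sigma$ maps $\cA$ into $A((z))$. The matrices \eqref{iter} lie in $M_r(\cA)$, and by induction
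\begin{equation}\label{omegan}
\Omega_n=\Psi^{-1}\partial^n\Psi.
\end{equation}

Next we show that $\Omega_p\in pM_r(\cA)$ for all large primes $p$. Every element of $L$ is a quotient of two power series with coefficients in the image of $R$ in $K(X_0)$. Inverting finitely many leading coefficients, we find a finitely generated $\fo$-algebra $R'$ with fraction field $K(X_0)$ such that
$$A\subset R'((\tau))\qquad\text{and}\qquad\Psi\in GL_r\bigl(R'((\tau))((z))\bigr).$$
We may also assume that $R'$ is stable under each $\partial/\partial\xi_i$, and that the Jacobian of the $\varphi_i$ is a unit in $R'((\tau))$.

The field $K$ is algebraically closed in $\KK$. So $R'\otimes K$ and $A\otimes K$ are geometrically integral, and the second has dimension $d+1$. Hence for all but finitely many primes $\fp$ of $\fo$, the rings $R'/\fp R'$ and $A/\fp A$ are domains, and the second has dimension $d+1$. Consider the map
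\begin{equation}\label{inj}
A/\fp A\longrightarrow (R'/\fp R')((\tau)).
\end{equation}
The images of $\varphi_0,\ldots,\varphi_d$ are algebraically independent over $\fo/\fp$. Indeed, as their Jacobian is nonzero, a relation of least degree would have all of its partial derivatives equal to zero, and so would be a $p$th power, where $p$ is the characteristic of $\fo/\fp$. Comparing dimensions, we see that \eqref{inj} is injective.

In characteristic $p$ the operator $\partial^p$ kills every Laurent series in $z$. By \eqref{omegan} and the injectivity of \eqref{inj}, the expansion of $\Omega_p$ vanishes over $A/\fp A$. As $C_A$ is integral modulo $\fp$, this means that $\Omega_p\in\fp M_r(\cA)$. A large rational prime $p$ is unramified in $K$, so applying this to all $\fp$ above $p$ gives $\Omega_p\in pM_r(\cA)$.

Now fix $b\in B(\CC)$, and let $W$ be a smooth connected curve mapping to the fiber of $\Spec(A\otimes_{\fo}\CC)$ above $b$. Lemma \ref{pcurv} applies to the induced family on $W\times C_b$, with the image of $\cA$ as the finitely generated ring. Any two points of an irreducible variety are joined by an irreducible curve. So only finitely many monodromy characters occur in the fiber above $b$.

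Finally, evaluation at a general point $(\rho,b)\in\cU'$ gives a homomorphism $A\to\CC$ lying above $b$. The identity $\partial\Psi=\Psi\Omega$ specializes at this point. By Lemma \ref{analytic}$(i)$, the specialized $\Omega$ is the connection matrix of $\cV_{\rho,b}$ in a rational frame, so the specialized connection has monodromy conjugate to $\rho$. Holding $b$ fixed, we find that $\mathrm{tr}\,\rho(\gamma)$ takes finitely many values on a nonempty analytic open subset of $X_0(\CC)$. As $X_0$ is irreducible, it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fib}]
The scheme $\Hom(Q,GL_r)_{\Qbar}$ has finitely many irreducible components. So by Proposition \ref{rigid}, $Q$ has only finitely many irreducible complex representations of each dimension, up to isomorphism. In particular its abelianization is finite.

Let $\rho:Q\to GL_r(\CC)$ be irreducible. Its isomorphism class is fixed by a finite index subgroup $\Pi$ of $\pi_1(B)$, corresponding to a finite \'etale cover $Y\to B$. By Schur's lemma, the projective representation defined by $\rho$ extends to a homomorphism
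$$\psi:\pi_1(S\times_BY)=N\rtimes\Pi\longrightarrow PGL_r(\CC).$$
Its image is irreducible, and so has reductive Zariski closure. Let $Z\cong C_0$ be the fiber above the base point of $Y$. Then $\psi$ is trivial on the fundamental group of each component of $Z$. Applying Theorem \ref{shaf} to $\psi$ followed by the adjoint representation, we find that $\psi(\pi_1(Z))=\psi(N)$ is finite. Since $\det\rho$ also has finite image, so does $\rho$.

Thus every semisimple representation of $Q$ has finite image. For an arbitrary $\rho$, it follows that some finite index subgroup $Q_1$ of $Q$ has unipotent image. If $\rho(Q_1)\neq1$, then $Q_1$ maps onto $\ZZ$, and so has a unitary character of infinite order. Inducing this character gives a semisimple representation of $Q$ with infinite image, which is impossible.
\end{proof}

It remains to attach a semistable fibration to a representation of a surface group.

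\begin{proof}[Proof of Theorem \ref{main}]
Assume that $\rho$ has finite image on every pair of pants. We may suppose that $\Sigma$ is not itself a pair of pants, so $3g-3+m\geq1$. Put $\Gamma=\pi_1(\Sigma)$. By Selberg's lemma, $\Gamma$ has a characteristic subgroup $\Gamma'$ of finite index such that $\rho(\Gamma')$ is torsion free. Let $\Gamma''$ be the subgroup generated by all $\Gamma$-conjugates of the groups $\Gamma'\cap\pi_1(P)$, as $P$ ranges over the pairs of pants. Then $\rho(\Gamma'')=1$, and $\Gamma''$ is preserved by every automorphism of $\Gamma$ induced by a homeomorphism of $\Sigma$. It suffices to show that $\Gamma'/\Gamma''$ is a quotient of a group $Q$ as in Theorem \ref{fib}.

Let $\Sigma'$ be the closed surface obtained by filling in the punctures of the cover corresponding to $\Gamma'$. Every simple loop in $\Sigma$ is freely homotopic into a pair of pants. So $\Gamma''$ contains every loop in the cover which lies over a power of a simple loop. In particular, $\Gamma'/\Gamma''$ is a quotient of $\pi_1(\Sigma')$.

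The moduli stack of stable $m$-pointed curves of genus $g$ is proper, and the smooth curves are dense in it \cite{knudsen}. So there is a family $\mathcal{C}\to B$ of such curves over a smooth projective curve defined over $\Qbar$, whose generic fiber is smooth and whose fiber at some point $b_0$ has $3g-3+m$ nodes. After a finite base change, the cover of the generic fiber corresponding to $\Gamma'$ is defined over the function field of $B$, has a rational point, and extends to a family of admissible covers $\mathcal{C}'\to\mathcal{C}$ over $B$ (see \cite{HM} and \cite{ACV}). Thus the fibers of $\mathcal{C}'$ are connected nodal curves, their nodes are exactly the points above the nodes of $\mathcal{C}$, and the covering is \'etale away from the nodes and the marked points.

At each node $\mathcal{C}'$ has a local equation $uv=\tau^a$, with $\tau$ a parameter on $B$. After a further base change we may assume that $a\geq2$ at all nodes above $b_0$. The minimal resolution $S$ of $\mathcal{C}'$ replaces each node by a chain of $a-1$ smooth rational curves. Hence $S\to B$ is a semistable fibration, and its fiber $C_0$ above $b_0$ has smooth components.

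The smooth fibers of $S\to B$ are copies of $\Sigma'$, and the monodromy acts through lifts of homeomorphisms of $\Sigma$. So $\pi_1(B^\circ)$ acts on $\Gamma'/\Gamma''$. Each vanishing cycle is isotopic to a component of the preimage of a simple loop in $\Sigma$, and is therefore trivial in $\Gamma'/\Gamma''$. The local monodromies are products of Dehn twists in vanishing cycles, so they act trivially on this quotient. By Lemma \ref{top} we obtain a surjection
$$\pi_1(S)\longrightarrow(\Gamma'/\Gamma'')\rtimes\pi_1(B)$$
which maps $N$ onto $\Gamma'/\Gamma''$.

The loops in $\Sigma$ which are collapsed at $b_0$ form a pants decomposition. So each component of $C_0$ is obtained by collapsing the boundary circles of a subsurface of $\Sigma'$ which is either an annulus around a vanishing cycle or lies over a pair of pants. In both cases its fundamental group has trivial image in $\Gamma'/\Gamma''$. Hence $\Gamma'/\Gamma''$ is a quotient of $Q$. By Theorem \ref{fib}, $\rho(\Gamma')$ is finite, and so is $\rho(\Gamma)$. The converse is trivial.
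\end{proof}

\section{Variations on the main theorem}

The hypothesis of Theorem \ref{main} can be weakened in two ways. The first is visible in the proof.

\begin{remark}
Fix one pants decomposition of $\Sigma$. It is enough to assume that $\rho$ has finite image on every simple loop, and on the images of the pieces of this decomposition under homeomorphisms of $\Sigma$. Indeed, one may define $\Gamma''$ using only these subgroups, and choose the fiber at $b_0$ to have the topological type of the given decomposition.
\end{remark}

The second is the uniform statement in Theorem \ref{uniform}, which follows by compactness. The limiting representation in the argument below need not be unitary, even when all of the $\rho_j$ have finite image, so the full strength of Theorem \ref{main} is used.

\begin{proof}[Proof of Theorem \ref{uniform}]
List the pairs of pants in $\Sigma$, up to isotopy and with repetitions allowed, as $P_1,P_2,\ldots$. Suppose the theorem fails. Then for each $j$ there are a field $k_j$ of characteristic zero or greater than $j$, and a representation $\rho_j:\pi_1(\Sigma)\to GL_r(k_j)$, such that
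$$|\rho_j(\pi_1(\Sigma))|>j\qquad\text{and}\qquad|\rho_j(\pi_1(P_i))|\leq c\ \text{ for }i\leq j.$$
Let $\rho$ be the ultraproduct of the $\rho_j$ with respect to a nonprincipal ultrafilter. Its matrix entries lie in a finitely generated field of characteristic zero, which we embed in $\CC$.

Any $c+1$ elements with distinct images under $\rho$ have distinct images under almost all $\rho_j$. So $|\rho(\pi_1(P_i))|\leq c$ for every $i$, and $\rho$ has finite image by Theorem \ref{main}. Its kernel is then finitely generated, and so is contained in $\ker\rho_j$ for almost all $j$. This bounds $|\rho_j(\pi_1(\Sigma))|$ for infinitely many $j$, a contradiction.
\end{proof}

\section{Applications to generating tuples}

We conclude with the case of a sphere $\Sigma$ with $n+1$ punctures, labeled $0,\ldots,n$. Choose standard loops $\gamma_0,\ldots,\gamma_n$ around the punctures with $\gamma_0\gamma_1\cdots\gamma_n=1$. Then $\pi_1(\Sigma)=F_n$ is free on $\gamma_1,\ldots,\gamma_n$, and a representation is the same as an $n$-tuple of matrices. Up to inner automorphisms, the orientation preserving homeomorphisms of $\Sigma$ fixing the puncture $0$ act on $F_n$ through the braid group, whose generators act on tuples by Hurwitz moves.

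\begin{lemma}\label{braid}
For each pair of pants $P$ in $\Sigma$ there are a braid $\beta$ and integers $1\leq a<b\leq n$ such that $\pi_1(P)$ is conjugate to
$$\beta\bigl(\langle\gamma_1\cdots\gamma_a,\ \gamma_{a+1}\cdots\gamma_b\rangle\bigr).$$
In particular, $\pi_1(P)$ is a free factor of rank two.
\end{lemma}

\begin{proof}
The three ends of $P$ divide the punctures into three nonempty sets. Let $a$ and $b-a$ be the sizes of the two sets not containing $0$. By the classification of surfaces, an orientation preserving homeomorphism fixing $0$ carries $P$ to the standard pair of pants which separates $\{1,\ldots,a\}$, $\{a+1,\ldots,b\}$ and the remaining punctures. This gives the first assertion. Replacing $\gamma_a$ and $\gamma_b$ by the two displayed products gives another basis of $F_n$, and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Let $\rho:F_n\to GL_r(\CC)$ have infinite image. By Theorem \ref{main}, $\rho(\pi_1(P))$ is infinite for some pair of pants $P$. With $\beta$ as in Lemma \ref{braid}, the tuple $y_i=\rho(\beta(\gamma_i))$ satisfies $(i)$. Part $(ii)$ holds because $\pi_1(P)$ is a free factor of rank two.
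\end{proof}

The same argument, applied to the finitely many pairs of pants in Theorem \ref{uniform}, gives a statement about finite groups. It applies in particular to every generating $n$-tuple of $SL_r(q)$, $r\geq2$, once the characteristic is large.

\begin{corollary}
Given $n\geq2$, $r$ and $c$, there is an integer $M$ with the following property. Let $k$ be a field of characteristic zero or greater than $M$, and let $x_1,\ldots,x_n\in GL_r(k)$ generate a group with more than $M$ elements. Then at most $M$ Hurwitz moves lead to a tuple $(y_1,\ldots,y_n)$ such that $\langle y_1\cdots y_a,\ y_{a+1}\cdots y_b\rangle$ has more than $c$ elements for some $1\leq a<b\leq n$.
\end{corollary}

\begin{proof}
Take $P_1,\ldots,P_t$ and $M$ from Theorem \ref{uniform}, and increase $M$ so that it bounds the lengths of the braids attached to $P_1,\ldots,P_t$ by Lemma \ref{braid}.
\end{proof}

\end{document}
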